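# Making Strongly Compact Cardinals Supercompact

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that set forcing can turn a strongly compact cardinal into a supercompact cardinal, with no assumption about the cardinals below it. Specifically, if $\kappa$ is strongly compact, there is a Woodin cardinal above $\kappa$, and the Cofinal Branch Hypothesis holds for short normal nice iteration trees above $\kappa$, then $\kappa$ is supercompact in a set generic extension. Consequently, given a proper class of Woodin cardinals and this hypothesis in all set generic extensions, one strongly compact cardinal and one supercompact cardinal are equiconsistent. We also prove, in ZFC, that every measurable cardinal lying between two supercompact cardinals is supercompact in a set generic extension.

## §0 Introduction and Preliminaries

Menas [Me] showed that a strongly compact cardinal need not be supercompact. Magidor [Ma] showed that the least strongly compact cardinal can be either the least measurable or the least supercompact cardinal. Apter [A] showed that supercompactness can hold or fail along the class of strongly compact cardinals in an essentially arbitrary pattern. The supercompact cardinals in all these models were already supercompact in the ground model. Indeed, by Hamkins' Gap Forcing Theorem [H], the usual reverse Easton iterations never create one. This work therefore leaves untouched the oldest question in the subject, whether a strongly compact cardinal has the consistency strength of a supercompact cardinal.

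There is evidence that it does. Goldberg [Go] proved from the Ultrapower Axiom that the least strongly compact cardinal is supercompact. You [Y] recently proved that GCH below a strongly compact cardinal implies GCH. The lower bounds supplied by inner model theory, as in [JSSS] and [T], remain below a Woodin limit of Woodin cardinals. Using a Woodin cardinal and an iterability hypothesis, Neeman and Steel [NS16] obtained equiconsistencies at the level of subcompact cardinals.

In this paper we use hypotheses of the same kind as in [NS16] to reach full supercompactness. We build no inner model, and instead create a supercompact cardinal by forcing. The statement $\mathrm{CBH}(\kappa)$, defined below, is a fragment of the Cofinal Branch Hypothesis of Martin and Steel [MS].

**Theorem 1.** *Let $V \models$ "ZFC + $\kappa$ is strongly compact + $\delta > \kappa$ is a Woodin cardinal + $\mathrm{CBH}(\kappa)$". Then for some partial ordering $R \in V$, $V^R \models$ "$\kappa$ is supercompact".*

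**Theorem 2.** *Let $V \models$ "ZFC + $\delta_0 < \kappa < \delta$ + $\delta_0$ and $\delta$ are supercompact + $\kappa$ is measurable". Then for some partial ordering $R \in V$, $V^R \models$ "$\kappa$ is supercompact".*

Theorem 1 falls short of the equiconsistency over ZFC alone, because it assumes the Woodin cardinal and $\mathrm{CBH}(\kappa)$. It asks nothing more of $\kappa$, which may be the least measurable cardinal. Theorem 2 uses no iterability hypothesis.

Let $T$ be the theory "ZFC + There is a proper class of Woodin cardinals + In every set generic extension, $\mathrm{CBH}(\kappa)$ holds for every cardinal $\kappa$". The theorems have the following corollaries.

1. The theories $T$ + "There is a strongly compact cardinal" and $T$ + "There is a supercompact cardinal" are equiconsistent.
2. Under $T$, an ordinal is strongly compact in some set generic extension iff it is supercompact in some set generic extension.
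3. Under $T$, successive set forcings can make any strongly compact cardinal alternately the least measurable cardinal and a supercompact cardinal.
4. In ZFC, if $\delta_0 < \delta$ are supercompact, then the least measurable cardinal above $\delta_0$ is supercompact in a set generic extension.

Theorem 1 is proved in Section 1, and Theorem 2 in Section 2. Section 3 contains the corollaries and some remarks.

We now fix some terminology. In forcing, $q \le p$ means that $q$ is stronger than $p$, and preorders are allowed. For an open (downward closed) subset $X$ of a partial ordering, $X^\perp$ is the set of conditions with no extension in $X$, and $\mathrm{reg}(X) = X^{\perp\perp}$. The set $X$ is *regular open* if $X = \mathrm{reg}(X)$.

An extender $E$ with critical point $\mu$ and length $\eta$ is *nice* if $\eta$ is inaccessible, $\mu < \eta < i_E(\mu)$, and $V_\eta \subseteq \mathrm{Ult}(V,E)$. Consider an iteration tree with models $M_\alpha$ and extenders $E_\alpha$.

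- It is *nice* if each $E_\alpha$ is nice in $M_\alpha$.
- It is *normal* if the lengths $\mathrm{lh}(E_\alpha)$ strictly increase and each $E_\alpha$ is applied to $M_\beta$ for the least $\beta$ with $\mathrm{crit}(E_\alpha) < \mathrm{lh}(E_\beta)$.
- It is *above $\kappa$* if all its critical points exceed $\kappa$.

From now on, "tree" means "normal nice iteration tree". The statement $\mathrm{CBH}(\kappa)$ says that for every tree on $V$ above $\kappa$ of length less than $\kappa$:

(i) if the length is a limit ordinal, the tree has a cofinal wellfounded branch;

(ii) if the length is a successor ordinal, every normal continuation by one more nice extender has a wellfounded last model.

The counterexamples to the unrestricted Cofinal Branch Hypothesis in [NS06] use extenders which are not nice.

We use the copying construction of [MS] and the following theorem of Woodin (see [St10, §7.2]). Let $\delta$ be Woodin and $\gamma < \delta$. Consider the sentences in $V_\delta$ of infinitary propositional logic with variables indexed by $\gamma$. Let $E \in V_\delta$ be nice with critical point $\mu > \gamma$. The *axioms of $E$* are the sentences
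$$\bigvee \big(i_E(\vec\varphi) \restriction \nu\big) \to \bigvee \vec\varphi,$$
where $\vec\varphi$ is a $\mu$-sequence of sentences from $V_\mu$ and $i_E(\vec\varphi) \restriction \nu \in V_{\mathrm{lh}(E)}$. Nice extenders witness that $\delta$ is Woodin, so the Lindenbaum algebra of these axioms, the *extender algebra*, is $\delta$-c.c. If a set $a \subseteq \gamma$ in an outer model satisfies all the axioms, then the sentences true of $a$ form a generic filter, and $a$ lies in the corresponding extension.

The forcing of Section 1 adapts the supercompact version [FW] of Radin forcing [R]. Lemmas 3 and 4 follow the pattern of the usual proof of the Prikry property (see [Gi]), and the ordinal $\zeta$ below is a weak repeat point in the sense of Mitchell [Mi]. Embeddings accompanied by a generic filter over the target model are studied in [HS]. Reducing long trees to short ones by means of a large cardinal goes back to Woodin (see [W] and [St22]), who used a supercompact cardinal.

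## §1 The Proof of Theorem 1

Call $\kappa$ *Boolean supercompact* if there is an ordinal $\theta > \kappa$ of cofinality $\kappa$ such that for every $\lambda \ge \theta + \omega$, there are

- an extender ultrapower $e : V \to N$, with $N$ transitive, $\mathrm{crit}(e) = \kappa$, and $e(\kappa) > \lambda$,
- a partial ordering $B \in e(V_\theta)$, and
- an $N$-generic filter $H \subseteq B$, with $H \in V$ and $e \restriction V_\lambda \in N[H]$.

Lemmas 1–5 show in ZFC that a Boolean supercompact cardinal can be forced to be supercompact. Lemmas 6 and 7 show that the cardinal $\kappa$ of Theorem 1 is Boolean supercompact.

The idea behind the forcing is as follows. Supercompact Radin forcing adds a sequence of sets resembling $e''V_\theta$. Here $V$ may contain no such sets, so we use names for them. The partial ordering $B$ may be larger than $e(\kappa)$, and its counterparts in $V$ may collapse $\kappa$. We never force with these counterparts outright: each name is forced to belong to all later sets on the sequence, and its condition can be strengthened only inside those sets.

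Fix a Boolean supercompact $\kappa$ and a witness $\theta$.

A *point* is a quadruple $d = (Q, \dot x, \dot F, b) \in V_\theta$, where $Q$ is a partial ordering and $b \in Q$ forces that $\dot F$ is a family of subsets of $\dot x$ closed under binary intersections. The triple $(Q,\dot x,\dot F)$ is the *template* of $d$. We write $d \Vdash \varphi$ for $b \Vdash_Q \varphi$. We write $d' \le d$ if the two points have the same template and $d'$ has the stronger condition. Let $\mathbb D$ be the partial ordering of all points.

For $z \in V_\theta$, write $z \lhd d$ if $d \Vdash \check z \in \dot x$. In this case the rank of $z$ is less than the rank of the template of $d$.

A *block* is a pair $(d,\dot C) \in V_\theta$ with $d \Vdash \dot C \in \dot F$. A *stem* is a finite sequence of blocks $\sigma = \langle (d_m,\dot C_m) : 1 \le m \le n\rangle$ such that $d_m \lhd d_{m'}$ and $\dot C_m \lhd d_{m'}$ whenever $m < m'$. The $d_m$ and $\dot C_m$ are the *entries* of $\sigma$, and $\sigma \lhd d$ means that $z \lhd d$ for every entry $z$.

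A *path* is a finite sequence of points $\langle c_1,\dots,c_r\rangle$ with $c_t \lhd c_{t'}$ whenever $t<t'$. It *fits* $\sigma$ if there are $0 = t_0 < t_1 < \dots < t_n = r$ such that for each $m \geq 1$,
$$c_{t_m} \le d_m, \qquad c_{t_m} \Vdash \check c_t \in \dot C_m \ \text{ for } t_{m-1} < t < t_m.$$
The templates along a path have increasing ranks. Hence the $t_m$ are unique, and at most one initial segment of a path fits a given stem.

Write $\tau \sqsubseteq \sigma$ if every path fitting $\tau$ fits $\sigma$. Strengthening points, shrinking the sets named by the $\dot C_m$, or replacing an initial segment by a $\sqsubseteq$-smaller one produces a $\sqsubseteq$-smaller stem, provided the result is a stem.

For a set $A$ of points, let $[\sigma,A]$ be the set of paths $\rho^\frown\rho'$ such that $\rho$ fits $\sigma$ and every term of $\rho'$ is in $A$. For a filter $F$ of regular open subsets of $\mathbb D$, define
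$$R(F) = \{(\sigma,A) : \sigma \text{ is a stem and } A \in F\},$$
$$(\sigma',A') \le (\sigma,A) \iff [\sigma',A'] \subseteq [\sigma,A].$$
The points of any stem form a path fitting that stem. This gives the following fact, which we use repeatedly.

$(\dagger)$ Every extension of $(\sigma,A)$ has a stem of the form $\tau^\frown\langle l_1,\dots,l_r\rangle$, where the points of $\tau$ form a path fitting $\sigma$ and the points of the blocks $l_m$ lie in $A$.

For $A \subseteq \mathbb D$ and a point $d$, let $A|d \in V_\theta$ be a canonical name for $\check A \cap \dot x$. Let
$$r(A) = \{d : d \Vdash \check A \cap \dot x \in \dot F\}.$$
This set is regular open. If $A$ is open, $d \in A \cap r(A)$, and $\sigma \lhd d$, then
$$[\sigma^\frown(d, A|d), A] \subseteq [\sigma,A]. \tag{1}$$

We next define the filter. Fix $\lambda \ge \theta+\omega$, and fix $e,N,B,H$ as in the definition of Boolean supercompactness. By recursion we define decreasing filters $F_\xi$ of regular open sets. Let $F_0$ be the improper filter, and take intersections at limit stages.

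Given $F_\xi$, choose $B$-names $\dot x,\dot F_\xi \in e(V_\theta)$ with
$$\dot x^H = e''V_\theta, \qquad \dot F_\xi^H = \{e''A : A \in F_\xi\}.$$
These two sets lie in $N[H]$. They have names in $e(V_\theta)$ because $\mathrm{cof}(\theta) = \kappa$ gives $\sup e''\theta < e(\theta)$. Let $H_\xi$ be the set of points $(B,\dot x,\dot F_\xi,b)$ of $N$ with $b \in H$, and put
$$W_\xi = \{A : A \text{ is regular open and } e(A) \cap H_\xi \ne \emptyset\}, \qquad F_{\xi+1} = F_\xi \cap W_\xi.$$
Let $\zeta$ be least with $F_{\zeta+1} = F_\zeta$. Put $F = F_\zeta$ and $R = R(F)$. Then $\zeta>0$, $F = \bigcap_{\xi<\zeta}W_\xi$, and also $F \subseteq W_\zeta$.

**Lemma 1.** *Let $\xi \le \zeta$.*

*(a) $W_\xi$ is a proper $\kappa$-complete filter. For open $X$, if $H_\xi$ meets $e(X)$ then $\mathrm{reg}(X) \in W_\xi$, and otherwise $X^\perp \in W_\xi$.*

*(b) For $z \in V_\theta$, $\{d : z \lhd d\} \in W_\xi$. For any countable family of finitary partial functions on $V_\theta$, the set of points forcing that $\dot x$ is closed under them is in $W_\xi$.*

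*(c) If $A_z \in W_\xi$ for all $z \in V_\theta$, then $\{d : \forall d' \le d\ \forall z \lhd d'\ (d' \in A_z)\} \in W_\xi$.*

*(d) If $A \in F_\xi$, then $r(A) \in W_\xi$.*

**Proof of Lemma 1:** Part (a) follows from the genericity of $H$ and the fact that $\mathrm{crit}(e) = \kappa$. The sets in (b)–(d) are regular open, and a statement true in $N[H]$ is forced by a member of $H_\xi$. This gives (b). It also gives (d), since $e(A) \cap e''V_\theta = e''A$.

For (c), some $d \in H_\xi$ forces that the generic filter meets $e(\vec A)_z$ for every $z \in \dot x$. If $d' \le d$ and $z \lhd d'$, then the regular open set $e(\vec A)_z$ is dense below $d'$, and so contains $d'$.

□ Lemma 1

Note that every stem of $N$ whose last point is in $H_\xi$ has the form $e(\sigma)^\frown(d,\dot C)$, where $\sigma$ is a stem of $V$ and $\dot C^H = e''C$ for some $C \in F_\xi$.

**Lemma 2.** *Let $\xi \le \zeta$, let $\sigma,\sigma'$ be stems, and let $C,C' \in F_\xi$. Let $\dot C,\dot C' \in e(V_\theta)$ be $B$-names whose values are $e''C$ and $e''C'$. The following are equivalent.*

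*(a) $[\sigma',C'] \subseteq [\sigma,C]$.*

*(b) For all sufficiently strong $d \in H_\xi$, $e(\sigma')^\frown(d,\dot C') \sqsubseteq e(\sigma)^\frown(d,\dot C)$ are stems of $N$.*

*(c) For some $d,d' \in H_\xi$, $e(\sigma')^\frown(d',\dot C') \sqsubseteq e(\sigma)^\frown(d,\dot C)$ are stems of $N$.*

**Proof of Lemma 2:** Assume (a). A path of $N$ with terms in $e''V_\theta$ is the image of a path of $V$. So for sufficiently strong $d \in H_\xi$, both sequences are stems, and $d$ forces that every ground model path in $[e(\sigma'),\dot C']$ with terms in $\dot x$ belongs to $[e(\sigma),\dot C]$.

Suppose $\rho^\frown\langle c\rangle$ fits $e(\sigma')^\frown(d,\dot C')$. Then $c \Vdash \rho \in [e(\sigma),\dot C]$. At most one initial segment of $\rho$ fits $e(\sigma)$, so $c$ forces the remaining terms into $\dot C$. Thus $\rho^\frown\langle c\rangle$ fits $e(\sigma)^\frown(d,\dot C)$, and (b) holds.

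Clearly (b) implies (c). Assume (c), and let $\rho \in [\sigma',C']$. For sufficiently strong $c \in H_\xi$, $e(\rho)^\frown\langle c\rangle$ is a path fitting $e(\sigma')^\frown(d',\dot C')$. It therefore fits $e(\sigma)^\frown(d,\dot C)$. Since $c \in H_\xi$, this gives $\rho \in [\sigma,C]$.

□ Lemma 2

For the next two lemmas, fix $\nu<\kappa$ and an $R$-name $\dot y$ for an element of $\nu$. Call a stem $\tau$ *decisive* if $(\tau,A)$ decides $\dot y$ for some $A \in F$. In $N$, the same word refers to $e(R)$ and $e(\dot y)$.

**Lemma 3.** *Suppose $\xi<\zeta$, $d^* \in H_\xi$, and $e(\tau)^\frown(d^*,\dot C^*)$ is a decisive stem of $N$. Then $\tau$ is decisive.*

**Proof of Lemma 3:** Let $y<\nu$ be the value decided. Let $C_0 \in F_\xi$ be such that $(\dot C^*)^H = e''C_0$. We define three open sets, to take care of the $W_\eta$ for $\eta = \xi$, for $\eta<\xi$, and for $\eta>\xi$.

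Let $X$ be the set of points $c$ such that $\tau^\frown(c,C_0|c)$ is a stem and, for some $A_c \in F$,
$$p_c = (\tau^\frown(c,C_0|c),A_c) \Vdash \dot y = y.$$
Fix such an $A_c$ for each $c \in X$. The set $X$ is open and is contained in $r(C_0)$. Any $c \le d^*$ forcing $\dot C^* = e(C_0) \cap \dot x$ is in $e(X)$. Hence $\mathrm{reg}(X) \in W_\xi$.

Let $Y = C_0 \cap r(C_0)$. By Lemma 1(d), $Y \in W_\eta$ for all $\eta<\xi$.

Call a stem $\pi^\frown(d,\dot C)$ *good* if there are $c \in X$, a name $\dot D$, and $d' \le d$ such that $\pi^\frown(c,\dot D)^\frown(d',\dot C)$ is a stem and
$$\pi^\frown(c,\dot D)^\frown(d',\dot C) \sqsubseteq \pi^\frown(d,\dot C).$$
Let $Z$ be the open set of points $d$ such that every stem with last point $\le d$ is good.

We claim that $\mathrm{reg}(Z) \in W_\eta$ whenever $\xi<\eta<\zeta$. If not, then by genericity, $N$ has a stem $e(\pi)^\frown(d,\dot C)$ which is not good, with $d \in H_\eta$. Write $\dot C^H = e''C$, where $C \in F_\eta$. Since $C \cap r(C) \in W_\xi$, there is $c \in X \cap C \cap r(C)$ with $\pi \lhd c$. By (1), $[\pi^\frown(c,C|c),C] \subseteq [\pi,C]$. Lemma 2 now shows that $e(\pi)^\frown(d,\dot C)$ is good, a contradiction.

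Fix a countable family of partial functions on $V_\theta$ which perform the following operations:

- given $d \in \mathrm{reg}(X \cup Y \cup Z)$, choose an extension of $d$ in $X \cup Y \cup Z$;
- given the entries of a good stem, choose witnesses $c,\dot D,d'$;
- given the entries of a block $(d,\dot C)$, choose a name for $\dot C \cap \check C_0$;
- given in addition $c \in X$, choose a name for $\dot C \cap \check A_c$.

By Lemma 1, there is $A \in F$ with $A \subseteq \mathrm{reg}(X \cup Y \cup Z)$ such that every $d \in A$ has these two properties:

(i) $d$ forces that $\dot x$ is closed under these functions;

(ii) if $c \in X$ and $c \lhd d$, then $d \in A_c \cap r(A_c)$.

We show that $(\tau,A) \Vdash \dot y = y$. Let $q \le (\tau,A)$. By $(\dagger)$,
$$q = (\tau'^\frown\langle l_1,\dots,l_r\rangle,A'),$$
where the point $d_m$ of each $l_m$ is in $A$. We extend $q$ in three steps to a condition below some $p_c$. At each step, (i) guarantees that the new entries are $\lhd$ all later points, so that we still have a stem.

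First, use the first operation to strengthen each $d_m$ into $X \cup Y \cup Z$.

Second, arrange that for some $m$, $d_m \in X$ and $d_1,\dots,d_{m-1} \in Y$. If all the $d_m$ are in $Y$, or $r=0$, choose $c \in X \cap A' \cap r(A')$ such that the stem of $q$ is $\lhd\, c$. Append $(c,A'|c)$, using (1). Otherwise let $m$ be least with $d_m \notin Y$. If $d_m \in X$, there is nothing to do. If not, then $d_m \in Z$, so the initial segment of the stem ending with $l_m$ is good. Use the second operation to insert a block with point in $X$ just before $l_m$. After renumbering, we have the desired $m$. Put $c = d_m$. By $(\dagger)$, all points after $\tau'$, including $c$, are still in $A$.

Third, intersect the names in $l_1,\dots,l_m$ with $C_0$. Intersect the names in the later blocks with $A_c$, and replace $A'$ by $A' \cap A_c$. We still have blocks, by $X \cup Y \subseteq r(C_0)$ and by (ii). Call the resulting condition $q'$.

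A path in the set associated with $q'$ has the form $\rho_0{}^\frown\rho_1{}^\frown\langle c'\rangle^\frown\rho_2$, where $\rho_0$ fits $\tau'$ and $c' \le c$. The path also lies in $[\tau,A]$. The stems $\tau$ and $\tau'$ are both empty or end with the same template, so $\rho_0$ fits $\tau$. Every term of $\rho_1$ is in $C_0$ and is $\lhd\, c'$, so $c'$ forces it into $C_0|c$. Every term of $\rho_2$ is in $A_c$. Hence $q' \le p_c$, as required.

□ Lemma 3

**Lemma 4.** *For every stem $\sigma$, there is a decisive stem $\tau \sqsubseteq \sigma$.*

**Proof of Lemma 4:** Let $S$ be the set of points $d$ such that some stem $\tau^\frown(d,\dot C)$ is decisive although $\tau$ is not. This set is open. By Lemma 3, no $H_\xi$ with $\xi<\zeta$ meets $e(S)$. Hence $S^\perp \in F$.

Fix countably many functions which, given the entries of a stem $\tau \not\sqsubseteq \sigma$, produce the terms of a path fitting $\tau$ but not $\sigma$. Let $A \in F$ be a subset of $S^\perp$ all of whose members force that $\dot x$ is closed under these functions.

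Choose an extension of $(\sigma,A)$ deciding $\dot y$. Write its stem as $\tau^\frown\langle l_1,\dots,l_r\rangle$ according to $(\dagger)$. The points $d_1,\dots,d_r$ of the $l_m$ are not in $S$. Removing these blocks one at a time, we see that $\tau$ is decisive.

Suppose $\tau \not\sqsubseteq \sigma$, and let $\rho$ be the chosen counterexample. Its terms are $\lhd\, d_m$ for every $m$. So $\rho^\frown\langle d_1,\dots,d_r\rangle$ is a path fitting $\tau^\frown\langle l_1,\dots,l_r\rangle$, and it therefore lies in $[\sigma,A]$. The stems $\tau$ and $\sigma$ are both empty or end with the same template. Hence $\rho$ fits $\sigma$, a contradiction.

□ Lemma 4

**Lemma 5.** *$R$ forces that $\kappa$ is $\lambda$ supercompact. Consequently, every Boolean supercompact cardinal is supercompact in a set generic extension.*

**Proof of Lemma 5:** A *lift* of $p = (\sigma,A) \in R$ is any condition of $e(R)$ of the form
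$$(e(\sigma)^\frown(d,\dot C),A^*), \qquad d \in H_\zeta,\quad \dot C^H = e''A.$$
Let $G$ be $V$-generic over $R$, and let $G^* \in V[G]$ be the set of all lifts of members of $G$. We record three properties of $G^*$.

*(a) $G^*$ is directed.* Given lifts of $p_0,p_1 \in G$, take $p \in G$ below both. By Lemma 2, the stem of a lift of $p$ with a sufficiently strong last point is $\sqsubseteq$ both given stems. Then intersect the two sets from $e(F)$.

*(b) Every $p \in G$ has a lift below $e(p)$.* Let $p = (\sigma,A)$. Since $F \subseteq W_\zeta$, there is $d \in H_\zeta \cap e(A \cap r(A))$ with $e(\sigma) \lhd d$. Apply (1) in $N$.

*(c) If $\nu<e(\kappa)$, every $e(R)$-name in $N$ for an element of $\nu$ is decided by a member of $G^*$.* Let $p \in R$, and let $e(\sigma)^\frown(d,\dot C)$ be the stem of a lift of $p$. By Lemma 4 in $N$, the last points of decisive stems $\sqsubseteq e(\sigma)^\frown(d,\dot C)$ are dense below $d$. So one of these points is in $H_\zeta$. The corresponding stem is the stem of a lift of some $p' \in R$, and $p' \le p$ by Lemma 2. Thus the conditions having a lift which decides the name are dense. This dense set is in $V$, because $H \in V$, and so $G$ meets it.

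Choose a $B$-name $\dot h_0 \in N$, forced to be a function from $\lambda$ to $e(\lambda)$, whose value is $e \restriction \lambda$. In $N$, let $\dot h$ be the $e(R)$-name for the set of pairs $(\alpha,\beta)$ such that the stem of some condition in the generic filter contains a point which has template $(B,\dot x,\dot F_\zeta)$ and forces $\dot h_0(\alpha) = \beta$. By $(\dagger)$, any two points with this template which occur in the generic filter are compatible. So $\dot h$ is forced to be a partial function on $\lambda$. Let $\dot z$ name its range. For each $\alpha<\lambda$, some member of $G^*$ forces
$$\dot h(\alpha) = e(\alpha). \tag{2}$$

In $V[G]$, let $P$ be the set of subsets of $\lambda$ which are ranges of partial functions on ordinals less than $\kappa$. Since $\lambda<e(\kappa)$, $\dot z$ is forced into $e(\dot P)$. For subsets of $P$, define
$$\dot X^G \in \mathcal U \iff \text{some member of } G^* \text{ forces } \dot z \in e(\dot X).$$
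By (a) and (b), this does not depend on the choice of name, and it defines a proper filter in $V[G]$. By (2), $\mathcal U$ is fine. By (c) and the fact that $\mathrm{crit}(e) = \kappa$, every function from $P$ into an ordinal $\nu<\kappa$ is constant on a set in $\mathcal U$. Hence $\mathcal U$ is an ultrafilter closed under intersections indexed by ordinals less than $\kappa$.

Suppose $f(z) \in z$ for $\mathcal U$-almost every $z$. By (a) and (c), there is $\alpha<\lambda$ such that some member of $G^*$ forces $e(\dot f)(\dot z) = \dot h(\alpha)$. By (2), $f$ takes the value $\alpha$ almost everywhere. So $\mathcal U$ is normal.

Since $\kappa \notin e''\lambda$, the same argument shows that no member of $G^*$ forces $\kappa \in \dot z$. Thus $\{z : \kappa \subseteq z\} \notin \mathcal U$. By fineness and completeness, $\kappa$ is a cardinal in $V[G]$. Therefore $P = P_\kappa(\lambda)$, and $\mathcal U$ witnesses that $\kappa$ is $\lambda$ supercompact.

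Finally, $R(F)$ depends on $\lambda$ only through $F$, and there are only set many possibilities for $F$. So a single $F$ arises for arbitrarily large $\lambda$. For this $F$, $R(F)$ forces that $\kappa$ is supercompact.

□ Lemma 5

For the rest of this section, assume the hypotheses of Theorem 1.

**Lemma 6.** *Let $j : V \to M$ be the ultrapower by a $\kappa$-complete ultrafilter. Let $\mathcal T \in V$ be a tree on $M$ above $j(\kappa)$, of any length $\eta$. Then $\mathcal T$ satisfies clauses (i) and (ii) in the definition of $\mathrm{CBH}(\kappa)$.*

**Proof of Lemma 6:** We cut off the models $M_\alpha$ of $\mathcal T$ at a rank which is fixed by their embeddings and is high enough to detect any illfoundedness. Let $X$ be an elementary submodel, of size less than $\kappa$, of a much larger rank initial segment of $V$, with $\mathcal T, j(\kappa) \in X$.

Copy the transitive collapse of $\mathcal T$ onto $M$ by the inverse of the collapse. We obtain a tree $\mathcal S$, which we index by $X \cap \eta$, and whose tree order is the restriction of that of $\mathcal T$. There are elementary maps
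$$\pi_\alpha : X \cap M_\alpha \to M^{\mathcal S}_\alpha, \qquad \sigma_\alpha : M^{\mathcal S}_\alpha \to M_\alpha \qquad (\alpha \in X \cap \eta),$$
which commute with the tree embeddings and satisfy $\sigma_\alpha \circ \pi_\alpha = \mathrm{id}$.

Indeed, $\pi_0$ is the inclusion, $\sigma_0$ is the identity, and $E^{\mathcal S}_\alpha = \pi_\alpha(E_\alpha)$. At successor stages both maps are given by the Shift Lemma. At a limit $\alpha \in X$, the set $X \cap [0,\alpha)_{\mathcal T}$ is cofinal in $X \cap \alpha$, and every element of $X \cap M_\alpha$ comes from $X \cap M_\beta$ for some $\beta$ in this set. So both maps are determined by commutativity. As usual, later maps agree with $\pi_\beta$ and $\sigma_\beta$ through the length of the extender used at $\beta$.

The maps $\sigma_\alpha$ show that the models of $\mathcal S$ are wellfounded. The tree $\mathcal S$ is normal, nice, and above $j(\kappa)$. It is computed from the collapse of $\mathcal T$ and from $\pi_0$, so $\mathcal S \in M$ by the closure of $M$ under sequences of length less than $\kappa$. Since $M \models \mathrm{CBH}(j(\kappa))$, clauses (i) and (ii) hold for $\mathcal S$.

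Suppose a continuation of $\mathcal T$ by one extender has an illfounded last model. Put the extender and a descending sequence into $X$. One more application of the Shift Lemma gives an illfounded continuation of $\mathcal S$. This proves (ii). For (i), there are three cases.

*Case 1: $\mathrm{cof}(\eta) = \omega$.* Take $X$ of size $2^{\aleph_0}$ and closed under $\omega$-sequences. Let $b$ be a cofinal wellfounded branch of $\mathcal S$. It generates a cofinal branch $c$ of $\mathcal T$, with $c \cap X = b$. A cofinal $\omega$-sequence from $b$ belongs to $X$, so $c \in X$. If $c$ were illfounded, $X$ would contain a sequence witnessing this. The maps $\pi_\alpha$ would carry it to a witness that $b$ is illfounded.

*Case 2: $\omega<\mathrm{cof}(\eta)<\kappa$.* Take $X$ with $X \cap \eta$ cofinal in $\eta$. A cofinal branch of $\mathcal S$ generates a cofinal branch of $\mathcal T$. A branch of uncountable cofinality is automatically wellfounded.

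*Case 3: $\mathrm{cof}(\eta) \ge \kappa$.* By strong compactness, there is an elementary $k : V \to M'$ with $\eta^* = \sup k''\eta<k(\eta)$. The branch $c^* = [0,\eta^*)_{k(\mathcal T)}$ is closed unbounded in $\eta^*$. The set $k''\eta$ is unbounded in $\eta^*$ and closed under suprema of $\omega$-sequences. Hence $\{\alpha<\eta : k(\alpha) \in c^*\}$ is unbounded in $\eta$. By elementarity, it is a chain of $\mathcal T$. It generates a cofinal branch, which is wellfounded as in Case 2.

□ Lemma 6

**Lemma 7.** *$\kappa$ is Boolean supercompact, with witness $\theta = \delta+\kappa$.*

**Proof of Lemma 7:** Let $\lambda \ge \theta+\omega$. Let $j : V \to M$ be the ultrapower by a fine $\kappa$-complete ultrafilter over $P_\kappa(V_\lambda)$. Put $\gamma = j(\kappa)$, so that $\lambda<\gamma<j(\delta)$. There is a function $t \in M$ with domain $\gamma$ whose range contains $j''V_\lambda$. Let
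$$a = \{\xi<\gamma : t(\xi) \in j''V_\lambda\}.$$

We carry out Woodin's genericity iteration on $M$, for the extender algebra at $j(\delta)$ with $\gamma$ variables. If $a$ satisfies all the axioms of $M_\alpha$, we stop. Otherwise, let $E_\alpha$ be a nice extender of $M_\alpha$ with an axiom false of $a$. Choose it of least length and, subject to this, with $i_{E_\alpha}(\mathrm{crit}(E_\alpha))$ least. Apply it to the model prescribed by normality. At limit stages, choose a cofinal wellfounded branch.

Lemma 6 lets us continue, provided the lengths strictly increase. To check this, suppose $E' \in M_{\alpha+1}$ is nice, has an axiom false of $a$, and has length at most $\eta = \mathrm{lh}(E_\alpha)$. The models $M_{\alpha+1}$ and $\mathrm{Ult}(M_\alpha,E_\alpha)$ agree past $\eta$, so $E' \in \mathrm{Ult}(M_\alpha,E_\alpha) \subseteq M_\alpha$. All three models have the same $V_\eta$, and $\eta$ is inaccessible in them. So $E'$ is nice in $M_\alpha$ and has the same axioms there. Moreover,
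$$i_{E'}(\mathrm{crit}(E'))<i_{E_\alpha}(\mathrm{crit}(E_\alpha)),$$
because the right side is inaccessible and greater than $\eta$ in $\mathrm{Ult}(M_\alpha,E_\alpha)$. This contradicts the choice of $E_\alpha$. All later models agree with $M_{\alpha+1}$ past $\eta$, which takes care of limit stages.

The process stops before stage $\Omega = |V^M_{j(\delta)}|^+$, by the usual argument. Otherwise, press down along the branch to $\Omega$. We get $\alpha<\alpha'$ on this branch such that $i_{\alpha,\alpha'}(\vec\varphi) = \vec\varphi\,'$, where $\vec\varphi$ and $\vec\varphi\,'$ occur in false axioms of the extenders $E$ and $E'$ applied to $M_\alpha$ and $M_{\alpha'}$ along the branch. Later critical points on the branch are at least $\mathrm{lh}(E)$. So the initial segment of $i_E(\vec\varphi)$ occurring in the first axiom is an initial segment of $\vec\varphi\,'$. It has a disjunct true of $a$, whereas $\vec\varphi\,'$ has none.

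Let $i : M \to N$ be the embedding into the last model. Let $B$ be the extender algebra of $N$, and let $H \in V$ be the $N$-generic filter given by $a$. Put $e = i \circ j$. This embedding has a set of generators, so it is an extender ultrapower. Its critical point is $\kappa$, and $e(\kappa) = \gamma>\lambda$. Also, $B \in e(V_\theta)$. Since $i$ is the identity on $\gamma$,
$$e''V_\lambda = i(t)''a \in N[H].$$
The inverse of the transitive collapse of this set is $e \restriction V_\lambda$.

□ Lemma 7

Lemmas 5 and 7 prove Theorem 1.

□ Theorem 1

## §2 The Proof of Theorem 2

Assume that $\delta_0<\kappa<\delta$, that $\delta_0$ and $\delta$ are supercompact, and that $\kappa$ is measurable. By Lemma 5, it suffices to show that $\kappa$ is Boolean supercompact.

In place of the extender algebra, we use Woodin's stationary tower $\mathbb P = \mathbb P_{<\delta}$ (see [La]). Its conditions are the sets $b \in V_\delta$ which are stationary in $\wp(\bigcup b)$. We have $b' \le b$ iff $\bigcup b \subseteq \bigcup b'$ and $Z \cap \bigcup b \in b$ for all $Z \in b'$.

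A set $Y$ *captures* $D \subseteq \mathbb P$ if $Y \cap \bigcup b \in b$ for some $b \in D \cap Y$. A set $Y' \supseteq Y$ *end extends $Y$ below $\mu$* if $Y' \cap V_\beta = Y \cap V_\beta$ for all $\beta \in Y \cap \mu$. Throughout this section, $\Theta = |V_\Theta|$ has cofinality greater than $\delta$.

The next lemma is the standard antichain catching argument of Foreman, Magidor, Shelah, and Woodin (see [La] and [Fo]). We include it in the form we need.

**Lemma 8.** *Suppose $Y \prec V_\Theta$, $|Y|<\delta$, $\delta \in Y$, and $D \in Y$ is dense in $\mathbb P$. Then some $Y' \prec V_\Theta$ of size less than $\delta$ end extends $Y$ below $\delta$ and captures $D$.*

**Proof of Lemma 8:** Let $S$ be the set of $Z \prec V_{\delta+1}$ of size less than $\delta$ such that no $Z' \prec V_{\delta+1}$ of size less than $\delta$ end extends $Z$ below $\delta$ and captures $D$.

Suppose $S$ is stationary. Let $k : V \to M'$ witness that $\delta$ is $2^\delta$ supercompact. Then $S \in k(\mathbb P)$, so there is $b \in k(D)$ with $b \le S$. In $M'$, choose $Z' \prec k(V_{\delta+1})$ of size less than $k(\delta)$ such that $Z'$ is closed under $k \restriction V_{\delta+1}$, $b \in Z'$, and $Z' \cap \bigcup b \in b$. Then $Z = Z' \cap V_{\delta+1} \in S$. However, $k(Z) = k''Z \subseteq Z'$, and
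$$k(Z) \cap k(V_\delta) = Z \cap V_\delta = Z' \cap V_\delta.$$
So $Z'$ witnesses that $k(Z) \notin k(S)$, a contradiction.

Thus $S$ is nonstationary, and $Y \cap V_{\delta+1} \notin S$ by elementarity. Let $Z'$ witness this, and put
$$Y' = \{f(z) : f \in Y \text{ is a function on } V_\delta,\ z \in Z' \cap V_\delta\}.$$
Then $Y \subseteq Y' \prec V_\Theta$ and $Y' \cap V_\delta = Z' \cap V_\delta$.

□ Lemma 8

**Lemma 9.** *Suppose $X \prec V_\Theta$, $|X|<\delta_0$, $\gamma,\delta \in X$, $\delta_0<\gamma<\delta$, and $a \subseteq X \cap \gamma$. Then there is $Y$ with $X \subseteq Y \prec V_\Theta$ and $Y \cap \gamma = X \cap \gamma$ for which the following holds. If $\pi : Y \to \bar Y$ is the transitive collapse, then $\pi''a \in \bar Y[H]$ for some $\bar Y$-generic $H \subseteq \pi(\mathbb P)$ with $H \in V$.*

**Proof of Lemma 9:** Suppose $\mu \in Y \prec V_\Theta$, where $\mu<\delta$ is measurable and $|Y|<\mu$. Take a normal measure over $\mu$ in $Y$, and adjoin to $Y$ an ordinal belonging to all of its measure one sets that lie in $Y$. This gives a proper end extension of $Y$ below $\mu$, of the same size. By repeating this $\omega$ or $\omega_1$ times, we can give $\sup(Y \cap \mu)$ either cofinality $\omega$ or cofinality $\omega_1$.

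Let $\langle \mu_\xi : \xi<\gamma\rangle \in X$ be an increasing sequence of measurable cardinals between $\gamma$ and $\delta$, with supremum $\beta$. Starting with $X$, treat the ordinals $\xi \in X \cap \gamma$ in increasing order, taking unions at limits. At step $\xi$, end extend below $\mu_\xi$ so that
$$\mathrm{cof}(\sup(Y \cap \mu_\xi)) = \omega \iff \xi \in a.$$
No step changes $Y \cap \gamma$, and later steps do not change $Y \cap \mu_\xi$.

Next, apply Lemma 8 successively to all dense sets in the current model, and repeat this $\omega$ times. End extension preserves earlier captures. The final model $Y$ therefore captures every dense subset of $\mathbb P$ which it contains. Hence
$$g = \{b \in Y \cap \mathbb P : Y \cap \textstyle\bigcup b \in b\}$$
collapses to a $\bar Y$-generic filter $H$.

For $\xi<\gamma$, let $b_\xi = \{Z \subseteq V_\beta : \mathrm{cof}(\sup(Z \cap \mu_\xi)) = \omega\}$. The sequence $\langle b_\xi : \xi<\gamma\rangle$ is in $Y$. For $\xi \in Y \cap \gamma$, we have $\xi \in a$ iff $b_\xi \in g$. Thus $\pi''a \in \bar Y[H]$.

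□ Lemma 9

**Lemma 10.** *$\kappa$ is Boolean supercompact, with witness $\theta = \delta+\kappa$.*

**Proof of Lemma 10:** Let $\lambda \ge \theta+\omega$, and take $\Theta>\lambda+\omega$. Let $U$ be a normal fine $\delta$-complete ultrafilter over $P_\delta(V_\lambda)$, and let $D$ be a normal measure over $\kappa$. Form the ultrapower $j_U$, and then iterate $D$ for $\lambda+1$ steps. Call the second embedding $j_1$, and put $j = j_1 \circ j_U : V \to M$. Then $\mathrm{crit}(j) = \kappa$ and $j(\kappa)>\lambda$.

Let $s = j_1(j_U''V_\lambda)$ and $\gamma = |s|^M$. Then $j''V_\lambda \subseteq s$ and $j(\kappa)<\gamma<j(\delta)$. Choose a bijection $t : \gamma \to s$ in $M$. Put
$$a = \{\xi<\gamma : t(\xi) \in j''V_\lambda\}, \qquad Q = j(V_\Theta).$$

We claim that every $Z \prec Q$ of size less than $\kappa$ with $\delta_0,j(\delta) \in Z$ embeds elementarily into $V_\Theta$ by a map fixing $\delta_0$ and sending $j(\delta)$ to $\delta$. Represent each element of $Z$ as $j(f)(s,\vec\kappa)$, where $\vec\kappa$ is a finite increasing sequence of critical points of the iteration. Use constant functions for $\delta_0$ and $j(\delta)$.

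A statement about finitely many of these elements holds in $Q$ iff there is $C \in D$ such that, for all increasing $\vec\alpha$ from $C$ and for $U$-almost every $x$, the corresponding statement about the values $f(x,\vec\alpha)$ holds in $V_\Theta$. There are fewer than $\kappa$ statements to consider, so one $C$ works for all the true ones. Assign to the relevant critical points members of $C$, in an order preserving way. Then choose one $x$ in all the relevant sets from $U$. The resulting values $f(x,\vec\alpha)$ define the embedding, proving the claim.

Let $k : V \to M'$ witness that $\delta_0$ is $|Q|$ supercompact. In $M'$, the set $k''Q$ is an elementary submodel of $k(Q)$ of size less than $k(\delta_0)$. By the claim in $M'$, there is an elementary $\sigma : Q \to k(V_\Theta)$ in $M'$ with $\sigma(\delta_0) = k(\delta_0)$ and $\sigma(j(\delta)) = k(\delta)$.

Apply Lemma 9 in $M'$ to $\mathrm{ran}(\sigma)$, $\sigma(\gamma)$, and $\sigma''a$. We obtain a transitive set $Q'$, an elementary $i : Q \to Q'$ which is the identity on $\gamma+1$, and a $Q'$-generic $H \subseteq i(j(\mathbb P))$ with $a \in Q'[H]$. These objects are in $M'$, and hence in $V$. Put $e_0 = i \circ j \restriction V_\Theta$. As in Lemma 7, $e_0''V_\lambda = i(t)''a$.

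Let $e : V \to N$ be the ultrapower by the extender derived from $e_0$ with generators in $e_0(V_{\lambda+\omega})$. It is wellfounded. Indeed, a descending sequence could be represented by functions from $V_{\lambda+\omega}$ into an ordinal less than $|V_{\lambda+\omega}|^+$. These functions lie in $V_\Theta$, so they would give a descending sequence in $Q'$.

The embeddings $e$ and $e_0$ agree on $V_{\lambda+\omega}$, and $e(V_{\lambda+\omega}) = e_0(V_{\lambda+\omega})$. So $H$ is $N$-generic for $B = e(\mathbb P) \in e(V_\theta)$, and both $a$ and $i(t)$ belong to $N[H]$. Therefore $e \restriction V_\lambda \in N[H]$. Finally, $\mathrm{crit}(e) = \kappa$ and $e(\kappa) = j(\kappa)>\lambda$.

□ Lemma 10

Lemmas 5 and 10 prove Theorem 2.

□ Theorem 2

## §3 The Corollaries and Concluding Remarks

The theory $T$ passes to set generic extensions, since small forcing preserves Woodin cardinals and a two-step iteration of set forcings is a set forcing. In a model of $T$, Theorem 1 applies to every strongly compact cardinal. As every supercompact cardinal is strongly compact, Corollaries 1 and 2 follow.

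For Corollary 3, alternate Theorem 1 with Magidor's forcing from [Ma], which makes a strongly compact cardinal the least measurable cardinal while preserving its strong compactness. Corollary 4 is a special case of Theorem 2.

□ Corollaries 1–4

Strong compactness is used twice in the proof of Theorem 1. In Lemma 7 it supplies a small set covering $j''V_\lambda$, which allows one Woodin cardinal to serve for every $\lambda$. In Case 3 of Lemma 6 it supplies branches through long trees. The two additional hypotheses of Theorem 1 are used only to make $j''V_\lambda$ generic over an iterate of $M$. By Lemma 5, the equiconsistency over ZFC would follow from a positive answer to this question: is every strongly compact cardinal Boolean supercompact?

In conclusion, we note that our forcing treats one cardinal at a time, and we do not claim that it preserves strongly compact cardinals below $\kappa$. A version treating many cardinals simultaneously could yield the patterns of [A] from strongly compact cardinals in place of supercompact ones. We leave this open.
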